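\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\sR}{{}^*\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\st}{\operatorname{st}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\gen}[1]{\langle #1\rangle}
\title{The structure of rough approximate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A symmetric subset $A$ of a metric group is a rough approximate subgroup if $AA$ lies close to a bounded number of translates of $A$. Gowers and Long showed that such sets lie behind partially associative operations, and asked for a description of them in the spirit of the theorem of Breuillard, Green and Tao. We give one, under the polynomial growth hypothesis used by Hrushovski and Rodr\'iguez Fanlo. Up to boundedly many translates, $A$ is the approximate image of an approximate subgroup of a Lie group, modulo the approximate image of a compact Lie group. Both groups have bounded dimension, and the errors do not grow with the size of $A$.
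\end{abstract}

\section{Introduction}

A subset of a group is \emph{symmetric} if it contains the identity and is closed under inverses. It is a \emph{$K$-approximate subgroup} if in addition its square is covered by $K$ of its left translates. Breuillard, Green and Tao \cite{BGT} proved that a finite $K$-approximate subgroup is covered by boundedly many translates of a set that is a nilprogression modulo a finite subgroup. This paper is about what becomes of that theorem when products are known only up to a small error.

Let $G$ be a group with a left-invariant metric $d$, which may take the value $\infty$. We write $|g|$ for $d(1,g)$, $B_r$ for the closed ball of radius $r$ about the identity, and $\nu_r(S)$ for the least number of closed balls of radius $r$ that cover $S$.

\begin{definition}
A symmetric set $A\subset G$ is a \emph{$(K,\delta)$-rough approximate subgroup} if $A^2\subset FAB_\delta$ for some set $F$ of size at most $K$, and $|aga^{-1}|\le K|g|$ for every $a\in A$ and $g\in G$.
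\end{definition}

The last condition is automatic when the metric is bi-invariant. The notion goes back to Tao \cite{Tao}, and the name to Gowers and Long \cite{GL}.

\begin{example}
Give a connected Lie group a left-invariant Riemannian metric, and fix a compact symmetric neighbourhood of the identity. Multiply the metric by a large constant, and let $A$ be a finite symmetric $\delta$-net of the neighbourhood. Then $A$ is a $(K,\delta)$-rough approximate subgroup, with $K$ independent of $\delta$ and of the constant. For $\mathrm{SO}(3)$, Green \cite{Green} showed that no dense part of the resulting multiplication table comes from a group.
\end{example}

So nilpotent groups will not suffice. In the concluding section of \cite{GL}, Gowers and Long asked for an analogue of the Breuillard--Green--Tao theorem for rough approximate groups, and suggested that Lie groups of bounded rank should appear in it. Our main result is such an analogue.

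\begin{theorem}\label{main}
For all positive integers $K$ and $m$ there is a constant $C$ with the following property. Let $0<\delta\le1/C$, and let $A$ be a $(K,\delta)$-rough approximate subgroup such that
\begin{equation}\label{growth}
\nu_\delta(A)\le\delta^{-K}\nu_1(A)<\infty .
\end{equation}
Then there exist
\begin{itemize}
\item a compact Lie group $Q$ of dimension at most $C$, whose identity component is central, and a map $\psi:Q\to A^C$;
\item a connected Lie group $P$ of dimension at most $C$, an open relatively compact $C$-approximate subgroup $\Lambda\subset P$, and a map $\phi:\Lambda^m\to A^C$,
\end{itemize}
such that the following hold, with $H=\psi(Q)$ and $B=B_{1/m}$.
\begin{enumerate}
\item[(i)] $\psi(st)\in\psi(s)\psi(t)B$ for all $s,t\in Q$.
\item[(ii)] $\phi(x)H\phi(x)^{-1}\subset HB$ for all $x\in\Lambda^m$.
\item[(iii)] $\phi(xy)\in\phi(x)\phi(y)HB$ whenever $x,y,xy\in\Lambda^m$.
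\item[(iv)] $A$ is covered by at most $C$ left translates of $\phi(\Lambda)HB$.
\end{enumerate}
Moreover, $\Lambda\subset\exp\{x:\|x\|\le1/m\}$ for a norm on the Lie algebra of $P$ that satisfies $\|[x,y]\|\le\|x\|\|y\|$.
\end{theorem}

The group $Q$ takes the place of the finite subgroup, and $\Lambda$ takes the place of the nilprogression. The last sentence says that $\Lambda$ lies in a neighbourhood on which commutators contract, and this is what remains of nilpotency.

Hypothesis (\ref{growth}) says that $A$ has bounded dimension, on average, over the scales from $\delta$ to $1$. Nothing is assumed about larger scales or about the ambient group, and $\nu_1(A)$ may be arbitrarily large. If $\nu_r(A)\le2^K\nu_{2r}(A)$ for all $r\ge\delta$, then rescaling the metric gives the conclusion with errors of size $O_{K,m}(\delta)$.

The closest earlier result is due to Hrushovski and Rodr\'iguez Fanlo \cite{HRF} (see also \cite{RFW}). Under the same growth hypothesis they showed that an ultraproduct of such sets has a Lie model. A Lie model describes $A$ at the scale of $A$ itself, and says nothing about its kernel, which contains all the finer structure. Theorem \ref{main} is related to their result as \cite{BGT} is related to Hrushovski's Lie model theorem \cite{Hr}. There are also structure theorems for genuine approximate subgroups, due to Carolino \cite{Car} in locally compact groups and to Hrushovski \cite{Hr2} in arbitrary groups. These do not apply here, since $AB_\delta$ need not be an approximate subgroup.

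\subsection{Partially associative operations}

Theorem 1.9 of \cite{GL} shows that a partial Latin square with many octahedra, and in particular a cancellative operation with many associative triples, has a dense part that is modelled in a group with a bi-invariant metric. It is asked in \cite{HRF} under what conditions this abstract group can be replaced by a Lie group. The next result gives a sufficient condition. All its hypotheses but the last are supplied by \cite{GL}.

\begin{corollary}\label{latin}
There is an absolute constant $\epsilon>0$ such that for all $c>0$, $K$ and $m$ there is a constant $C$ with the following property. Let $X,Y,Z$ be $1$-separated sets of size $n$ in a group with a bi-invariant metric, and suppose that $d(xy,Z)\le\epsilon$ for at least $cn^2$ pairs $(x,y)\in X\times Y$. Suppose also that, for some $b\ge C$, no ball of radius $b$ contains more than $b^K$ points of $X$.

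Then there are $Q,P,\Lambda$ as in Theorem \ref{main}, and maps $\psi,\phi$ satisfying (i)--(iii) with $B=B_{b/m}$, such that the set $S=\phi(\Lambda)\psi(Q)$ has $\nu_{b/m}(S)\le Cn$. Furthermore, there are $u$ and $v$ such that at least $n^2/C$ of the above pairs satisfy $x\in uSB$ and $y\in SvB$.
\end{corollary}

\begin{proof}
By \cite[Theorem A.14]{GL}, if $\epsilon$ is small enough then there are $K'=K'(c)$, a $(K',1)$-rough approximate subgroup $A$ with $\nu_1(A)\le K'n$, and elements $u_0,v_0$, such that at least $n^2/K'$ of the pairs have $x\in u_0AB_1$ and $y\in Av_0B_1$. At least $n/K'$ points of $X$ lie in $u_0AB_1$, so $\nu_{b/2}(A)\ge n/(K'b^K)$. Divide the metric by $b/2$. For large $b$, (\ref{growth}) then holds with $\delta=2/b$ and exponent $K+1$. Apply Theorem \ref{main} with $100m$ in place of $m$. Conclusion (iv) covers $A$ by boundedly many left translates of a small neighbourhood of $S$, and on taking inverses we obtain the same for right translates. The pigeonhole principle gives $u$ and $v$. The bound on $\nu_{b/m}(S)$ holds because $S$ lies in a bounded power of $A$.
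\end{proof}

\subsection{Where the Lie group comes from}

We work in an ultraproduct. At a well-chosen scale, the elements near the identity form a vector space $V$, which we call the \emph{noise}. A Lie model gives a map from part of $A$ to a Lie group that is multiplicative up to an infinitesimal error, but that error is typically far larger than the image of the noise.

We therefore look for the best such map, allowing the bracket of the target to vary as well. The error is a cocycle, and averaging shows that it can be reduced for as long as the map fails to detect the noise. Correcting approximate homomorphisms by averaging is an idea of Grove, Karcher and Ruh \cite{GKR} and of Kazhdan \cite{Kaz}, and the strategy is reminiscent of Ruh's work on almost flat manifolds \cite{Ruh}.

The bracket obtained in this way satisfies the Jacobi identity only approximately, and we cannot afford any loss in correcting it. Section \ref{jacobi} shows that no loss is necessary if one increases the dimension. Passing to a fibre product with the resulting Lie group then removes the directions of $V$ that have been detected, and we repeat. Whatever is never detected lies in a rough subgroup, and that is the source of $Q$. We do not use the Breuillard--Green--Tao theorem.

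\section{Obtaining Euclidean noise}

Suppose that Theorem \ref{main} fails for some $K$ and $m$, and take an ultraproduct of counterexamples for $C=1,2,\dots$. We obtain an internal set $A$ that satisfies the hypotheses with $\delta$ infinitesimal. To reach a contradiction it is enough to find internal objects as in the theorem, with $C$ finite and with infinitesimal errors.

We write $x=O(r)$ if $x/r$ is finite, $x=o(r)$ if it is infinitesimal, and $x\approx y$ if $x-y=o(1)$. Two consequences of countable saturation will be used repeatedly. An internal function that is finite (or infinitesimal) at each point of an internal set is uniformly so, and countably many infinitesimals have a common infinitesimal upper bound. The exponents $k$ and the radii $\rho,s$ below are standard.

For an internal symmetric set $A$, let $\gen A=\bigcup_kA^k$. A set $S\subset\gen A$ is \emph{thick} if each $A^k$ is covered by finitely many translates $gS$ with $g\in\gen A$. A homomorphism $h$ from a subgroup of $\gen A$ to a second countable locally compact group is \emph{definable} if, for every $k$ and every compact subset $D$ of an open set $W$, there is an internal set $S$ with $h^{-1}(D)\cap A^k\subset S\subset h^{-1}(W)$. By saturation, such a homomorphism is given in coordinates by the standard part of an internal function.

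\begin{definition}
A \emph{frame} consists of an internal symmetric set $A$, normal subgroups $\I\subset\N$ of $\gen A$, and a definable homomorphism with kernel $\I$ from $\N$ onto a finite-dimensional real vector space $V$, such that
\begin{enumerate}
\item[(F1)] $\N\subset A\I$;
\item[(F2)] $A^2\subset FA\I$ for some finite set $F\subset\gen A$;
\item[(F3)] $A\subset X\N$ for some hyperfinite set $X\subset A$.
\end{enumerate}
We fix an internal function $\theta$ such that, for $g\in\gen A$, the value $\theta(g)$ is finite exactly when $g\in\N$, and $\st\theta$ is the given homomorphism.
\end{definition}

Conjugation gives a linear action of $\gen A$ on $V$, which is bounded on each $A^k$.

\begin{lemma}\label{start}
There is a frame $(A_0,\N_0,\I_0,V_0)$ such that $A_0\subset A^2$, finitely many left translates of $A_0$ cover $A$, and $|u|\approx0$ for every $u\in\I_0$.
\end{lemma}

\begin{proof}
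At the cost of a constant factor in the error we may take $F\subset A^3$. For each $k$ there is then a finite set $F_k\subset\gen A$ with $A^k\subset F_kAB_{O(\delta)}$.

We first choose a scale. Let $J=\lfloor\log_2(1/\delta)\rfloor$. For $0\le j<J$ the numbers $\log(\nu_{2^j\delta}(A)/\nu_{2^{j+1}\delta}(A))$ are non-negative, and their average is at most $K$. By the Hardy--Littlewood maximal inequality, at least half the indices $j$ have the property that the average over every interval containing $j$ is at most $4K$. By saturation we can choose such a $j$ for which $\delta_1=2^j\delta$ is either infinitely larger or infinitely smaller than each of the countably many numbers $\delta$, $1$ and $d(1,fA)$, where $f\in\bigcup_k F_k$. Then $\nu_{a\delta_1}(A)=O(\nu_{b\delta_1}(A))$ for all standard $a,b>0$.

Let $U$ be the group of $g\in\gen A$ with $|g|=O(\delta_1)$, modulo those with $|g|=o(\delta_1)$, and give it the metric $\st(d/\delta_1)$. Both groups are normal in $\gen A$. If $g\in fAB_{O(\delta)}$ and $|g|=O(\delta_1)$, then $d(1,fA)$ is $O(\delta_1)$ and hence $o(\delta_1)$. It follows that $g\in A^2B_{o(\delta_1)}$. Thus every element of $U$ is represented in $A^2$, and $U$ is complete by saturation.

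Suppose that $A^2\cap B_{b\delta_1}$ contains $t$ points at mutual distances greater than $a\delta_1$, where $a<b$. Translating them by a maximal $3b\delta_1$-separated subset of $A$ gives at least $t\,\nu_{3b\delta_1}(A)$ such points in $A^3$. But $A^3$ is covered by $O(\nu_{a\delta_1/3}(A))$ balls of radius $a\delta_1/2$, so $t$ is bounded. Closed balls in $U$ are therefore compact.

The inner automorphisms of $U$ are $K^2$-Lipschitz, so $U$ has arbitrarily small conjugation-invariant neighbourhoods of the identity. By a theorem of Grosser and Moskowitz \cite{GM}, such a locally compact group has an open normal subgroup $U_1\cong V_0\times Z$, with $V_0$ a vector group and $Z$ compact.

Let $A_0$ be the set of elements of $A^2$ that normalize $U_1$. Since $U_1$ is open and compactly generated, there is a finite set $Y\subset U_1$ such that $a\in A^2$ belongs to $A_0$ if and only if $a^{\pm1}Ya^{\mp1}\subset U_1$. These are internal conditions, because $U_1$ is also closed. Divide $A$ into finitely many classes according to the approximate positions of the points $aya^{-1}$ with $y\in Y$. If $a$ and $a'$ are in the same class, then $a^{-1}a'\in A_0$. So finitely many translates of $A_0$ cover $A$.

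Let $\N_0$ and $\I_0$ be the preimages of $U_1$ and $Z$ in $\gen{A_0}$. They are normal, as $Z$ is the largest compact subgroup of $U_1$, and the projection to $V_0$ is definable. Every element of $U$ is represented in $A_0$, which gives (F1). Two elements of $A_0^2$ in the same set $fAB_{O(\delta)}$ have a quotient that lies in $A^2B_{O(\delta)}$ and normalizes $U_1$, and so lies in $A_0\I_0$. This gives (F2), and (F3) holds because $\nu_\delta(A)$ is hyperfinite.
\end{proof}

We shall not need the original set again until the end, so $A$ now denotes the set belonging to an arbitrary frame.

A \emph{$k$-net} is an internal set $X\subset A^k$ that contains $1$ and is maximal subject to $|\theta(x^{-1}y)|\ge1$ for distinct $x,y\in X$. By (F2), (F3) and a packing argument in $V$, nets exist and are hyperfinite, and only boundedly many points of $X$ lie within a bounded $\theta$-distance of any given point. Putting $t(g)=\max(0,2-|\theta(g)|)$, we define weights
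\[w_x(g)=t(x^{-1}g)\Big/\max\Big(\tfrac12,\sum_{y\in X}t(y^{-1}g)\Big),\]
which sum to $1$ on $A^k\I$. An internal function $\xi$ is \emph{regular} if $\xi(gu)\approx\xi(g)$ for all $g\in\gen A$ and $u\in\I$. The weights are regular. A set is \emph{closed} if it has the form $T\I$, where $T$ is a countable intersection of internal subsets of some $A^k$.

The next two results adapt known arguments, and are proved in the appendix.

\begin{lemma}\label{measure}
For every $k$ there is a hyperfinite measure $\mu$ on $\gen A$, of finite total mass, such that $A^3\I$ has positive Loeb measure, and $\int\xi(ag)\,d\mu(g)\approx\int\xi\,d\mu$ whenever $a\in A^k\I$ and $\xi$ is a bounded regular function supported in $A^k\I$.
\end{lemma}

A \emph{Lie model} for a frame is a definable homomorphism $\pi$ from a subgroup of $\gen A$ onto a connected Lie group $M$, such that $\N\subset\ker\pi$, and the preimage of each compact neighbourhood of the identity is thick and is contained in some $A^k\I$.

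\begin{proposition}\label{model}
If $T$ is a closed thick symmetric set that contains $\N$, then there is a Lie model whose kernel is contained in $T^9$.
\end{proposition}

\section{Brackets that almost satisfy the Jacobi identity}\label{jacobi}

For a skew bilinear map $c$, write $J(c)$ for the trilinear map
\[(x,y,z)\mapsto c(c(x,y),z)+c(c(y,z),x)+c(c(z,x),y).\]
Let $\mathcal O$ be the ring of finite hyperreals.

\begin{proposition}\label{lift}
Let $0\ne e\in\mathcal O$, and let $c$ be a skew bilinear product on $\mathcal O^d$ with $J(c)\equiv0$ mod $e$. Then there are a Lie algebra $\mathfrak p$ over $\mathcal O$, free of finite rank, and a linear surjection $p:\mathfrak p\to\mathcal O^d$ such that $p[x,y]\equiv c(px,py)$ mod $e$.
\end{proposition}

\begin{proof}
Let $\mathbb K\subset\sR$ be the real closure of the field generated by $e$ and the structure constants of $c$, and let $R=\mathbb K\cap\mathcal O$. Since $\mathbb K$ has finite transcendence degree, the valuation ring $R$ has only finitely many prime ideals. It is enough to prove the statement over $R$ and then extend scalars. We do so, for all $d$, $c$ and $e$, by induction on the number of primes that contain $e$. If $e$ is a unit, we take $\mathfrak p$ to be abelian.

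Otherwise, let $\mathfrak q$ be the smallest prime containing $e$. The localization $R_{\mathfrak q}$ is a convex valuation ring of a real closed field, so it has a subfield $\kappa$ that maps isomorphically onto its residue field. Each structure constant is the sum of an element of $R\cap\kappa$ and an element of $\mathfrak q$, and elements of $\mathfrak q$ are nilpotent mod $e$. Therefore the $(R\cap\kappa)$-subalgebra $S$ of $R_{\mathfrak q}/eR_{\mathfrak q}$ generated by the structure constants is a finitely generated module. It is torsion-free, since it lies in a vector space over $\kappa$, and hence it is free over the valuation ring $R\cap\kappa$.

The product $c$ makes $S^d$ a Lie algebra. Let $\mathfrak p_1=S^d\otimes_{R\cap\kappa}R$. The natural map from $\mathfrak p_1$ onto $(R/eR_{\mathfrak q})^d$ preserves brackets. Lift it to a linear map $p_1:\mathfrak p_1\to R^d$, which is surjective by Nakayama's lemma. Looking at a basis, we find $t\in R\setminus\mathfrak q$ and a skew bilinear map $\gamma:\mathfrak p_1\times\mathfrak p_1\to R^d$ such that, with $e_1=e/t$,
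\[c(p_1x,p_1y)=p_1[x,y]+e_1\gamma(x,y).\]
Note that $e$ divides $e_1^2$, since $e/t^2\in\mathfrak q$. Define a skew product on $\mathfrak p_1\oplus R^d$ by
\[c'((x,u),(y,v))=\big([x,y],\ \gamma(x,y)+c(p_1x,v)+c(u,p_1y)\big).\]
The map $p'(x,u)=p_1x+e_1u$ takes $c'$ to $c$ mod $e$. The first component of $J(c')$ vanishes, so applying $p'$ shows that $e_1$ times the second component is divisible by $e$. That is, $J(c')\equiv0$ mod $t$.

Fewer primes contain $t$ than $e$. By induction there are a Lie algebra $\mathfrak p_2$, free of finite rank, and a surjection $(a,b):\mathfrak p_2\to\mathfrak p_1\oplus R^d$ that takes the bracket to $c'$ mod $t$. Let
\[\mathfrak p=\{(x,z)\in\mathfrak p_1\times\mathfrak p_2:x\equiv az\bmod t\},\qquad p(x,z)=p'(x,bz).\]
Then $\mathfrak p$ is a Lie subalgebra, it is free of finite rank, and $p$ is surjective. The map $(x,z)\mapsto(x,bz)$ takes the bracket to $c'$, exactly in the first component and mod $t$ in the second. Since $e_1t=e$, the result follows.
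\end{proof}

\section{Improving a Lie model}\label{improve}

Fix a frame and a Lie model $\pi$, with target $M$. Identify the Lie algebra of $M$ with $\R^d$, and call its bracket $c_0$. For any skew product $c$ near $c_0$, let $x*y$ be the Baker--Campbell--Hausdorff series, in Dynkin's form, evaluated using $c$. It is analytic in $(c,x,y)$ for small $x$ and $y$, and it satisfies $x*0=0*x=x$ and $x*(-x)=0$.

\begin{lemma}\label{assoc}
Near $(c_0,0,0,0)$ we have $(x*y)*z-x*(y*z)=\sum_iJ_i(c)\,a_i(c,x,y,z)$, where the $J_i(c)$ are the coefficients of $J(c)$ and the $a_i$ are analytic.
\end{lemma}

\begin{proof}
Modulo the $J_i$ the series is formally associative. So each term of the left-hand side that is homogeneous in $(x,y,z)$ belongs to the ideal they generate. Ideals in a ring of formal power series are closed, and that ring is faithfully flat over the ring of convergent power series.
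\end{proof}

Fix a small $\rho>0$, such that the lemma holds and $\exp$ is injective on the ball of radius $100\rho$. Let $\Omega_s=\pi^{-1}(\exp\{x:|x|<s\})$. Choose an internal function $f_0$ such that $f_0\approx\log\pi$ on $\Omega_{100\rho}$ and $|f_0|>50\rho$ on the rest of $\gen A$. Choose $k$ with $\Omega_{3\rho}\subset A^k\I$, and let $X$ be a $k$-net.

\begin{definition}
Let $r$ be a positive infinitesimal. An \emph{$r$-chart on $\Omega_s$} consists of a skew product $c\approx c_0$ and an internal function $f$ with $f\approx\log\pi$ on $\Omega_s$, such that $f(u)=O(r)$ for $u\in\N$, and
\begin{equation}\label{chart}
J(c)=O(r),\qquad f(gh)=f(g)*f(h)+O(r)\quad\text{whenever }g,h,gh\in\Omega_s.
\end{equation}
The chart is \emph{sharp} if (\ref{chart}) holds with $o(r)$ in place of $O(r)$, and $f(u)=o(r)$ for $u\in\I$.
\end{definition}

For a sharp chart, $u\mapsto\st(f(u)/r)$ induces an additive map $\ell:V\to\R^d$. It is bounded on bounded sets, and is therefore linear. It records how much of the noise the chart detects. Our first task is to show that nothing is lost by shrinking the domain of a chart.

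\begin{lemma}\label{extend}
If $s\le2\rho$, then every $r$-chart on $\Omega_s$ agrees up to $O(r)$ with an $r$-chart on $\Omega_{3s/2}$. If the first is sharp, then we may take the second to be sharp.
\end{lemma}

\begin{proof}
Let $g_1$ be a point of $X$ that minimizes $|f_0(g_1)-f_0(g)/2|$, and let $g_2=g_1^{-1}g$. For $g\in\Omega_{3s/2}$ we have $\log\pi(g_1)=\log\pi(g_2)=\frac12\log\pi(g)$. Define $f'(g)=f(g_1)*f(g_2)$.

Let $g,h,gh\in\Omega_{3s/2}$, and put $a=g_1^{-1}(gh)_1$ and $b=(gh)_1^{-1}gh_1$. Then
\[g_2h_1=ab,\qquad g_1a=(gh)_1,\qquad bh_2=(gh)_2.\]
Up to $O(s^2)$, the logarithms of $\pi(a)$, $\pi(b)$ and $\pi(ab)$ are half those of $\pi(h)$, $\pi(g)$ and $\pi(gh)$. Since $\rho$ is small, all three elements lie in $\Omega_s$. By (\ref{chart}) and Lemma \ref{assoc}, both $f'(g)*f'(h)$ and $f'(gh)$ are equal to $f(g_1)*f(a)*f(b)*f(h_2)$ up to the permitted error. Also, $f'$ agrees with $f$ on $\Omega_s$ up to that error.
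\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}\label{sharpen}
Every $r$-chart $(c,f)$ on $\Omega_\rho$ agrees up to $O(r)$ with a sharp $r$-chart on $\Omega_{2\rho}$.
\end{lemma}

\begin{proof}
It is enough to find the sharp chart on some $\Omega_s$. Indeed, we can then extend it by Lemma \ref{extend}, and the agreement persists on $\Omega_\rho$ because both charts satisfy (\ref{chart}). So throughout the proof the variables lie in $\Omega_s$ for a sufficiently small $s$.

Replace $f(g)$ by $\sum_xw_x(g)f(x)$, and then by $(-f(1))*f(g)$. This changes $f$ by $O(r)$. Afterwards $f(1)=0$, and $f(gu)=f(g)+o(r)$ for $u\in\I$. The function
\[\sigma(g,h)=r^{-1}\big((f(g)*f(h))*(-f(gh))\big)\]
is therefore finite, and regular in each variable. We use the same letter for its standard part. Similarly, by Lemma \ref{assoc} there is a standard analytic function $\alpha$, defined near the identity of $M^3$, such that
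\[(x*y)*z=(r\alpha)*(x*(y*z))+o(r).\]
It vanishes if $J(c)=o(r)$. We evaluate functions on $M$ at elements of $\Omega_s$ by means of $\pi$, and we write $g\cdot v$ for $\mathrm{Ad}_{\pi(g)}v$.

For finite $v$ we have, up to $o(r)$,
\[((rv)*x)*y=(rv)*(x*y),\qquad f(g)*((rv)*y)=(r\,g\cdot v)*(f(g)*y).\]
Evaluating $f(g)*f(h)*f(l)$ in two ways now gives
\begin{equation}\label{cocycle}
\partial\sigma(g,h,l):=g\cdot\sigma(h,l)-\sigma(gh,l)+\sigma(g,hl)-\sigma(g,h)=-\alpha(g,h,l).
\end{equation}
If $b$ is finite and regular, then replacing $f$ by $(rb)*f$ adds to $\sigma$ the coboundary $\partial b(g,h)=g\cdot b(h)-b(gh)+b(g)$.

\emph{Step 1: making $\sigma$ smooth.} Let $\mu$ be given by Lemma \ref{measure}, with a sufficiently large exponent. Let $\chi\ge0$ be a smooth bump function on $M$, with small support and with $\chi(x^{-1})=\chi(x)$. Since every $\Omega_s$ is thick, we may normalize it so that $\int\chi\,d\mu=1$. Let $b(g)=\int\sigma(g,l)\chi(l)\,d\mu(l)$, which is the standard part of a regular internal function. Integrating (\ref{cocycle}) over $l$, we find that $\sigma_1=\sigma-\partial b$ satisfies
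\[\sigma_1(g,h)=\int\sigma(g,l)\big(\chi(h^{-1}l)-\chi(l)\big)\,d\mu(l)+\int\alpha(g,h,l)\chi(l)\,d\mu(l).\]
Thus $\sigma_1(g,h)$ is a smooth function of $\pi(h)$, with derivatives bounded uniformly in $g$.

Let $\check\mu$ be the image of $\mu$ under inversion, which is right invariant in the sense of Lemma \ref{measure}. Since $\sigma_1$ also satisfies (\ref{cocycle}),
\[\sigma_1(g,h)=\int l^{-1}\cdot\big(\sigma_1(lg,h)-\sigma_1(l,gh)+\sigma_1(l,g)-\alpha(l,g,h)\big)\chi(l)\,d\check\mu(l).\]
The last three terms contribute smooth functions of $(\pi(g),\pi(h))$. So does the first, as we see on substituting $lg^{-1}$ for $l$. After replacing $f$ by $(-rb)*f$, we may therefore assume that $\sigma$ is a standard smooth function on $M^2$. It vanishes when either argument is the identity.

\emph{Step 2: changing the bracket.} For a smooth cochain $\tau$ on $M$, let $D\tau$ be the alternating sum, over all orderings of the variables, of its multilinear Taylor term in exponential coordinates. This is van Est's map \cite{vE}. On cochains that vanish when an argument is the identity, it takes $\partial$ to the Lie algebra differential.

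If $\gamma$ is a standard skew product, then replacing $c$ by $c+r\gamma$ adds to $\sigma$ an analytic function with leading term $\frac12\gamma$, and so adds $\gamma$ to $D\sigma$. We may therefore assume that $D\sigma=0$. Equation (\ref{cocycle}), with the new $\alpha$, then gives $D\alpha=0$.

On the other hand, the trilinear term of the associator of $*$ is
\[\tfrac14\big(c(c(x,y),z)-c(x,c(y,z))\big)\]
plus terms that are symmetric in two of the variables. Its alternating sum is $J(c)$. Hence $D\alpha=\st(J(c)/r)$. It follows that $J(c)=o(r)$, and therefore that $\alpha=0$.

\emph{Step 3: removing $\sigma$.} Now $\sigma$ is a smooth cocycle, so
\[(v,x)(w,y)=(v+x\cdot w+\sigma(x,y),\,xy)\]
defines a local Lie group. Since $D\sigma=0$, its Lie algebra is a semidirect product. Integrating the splitting gives a local homomorphism $x\mapsto(\beta(x),x)$, which means that $\sigma+\partial\beta=0$. Replacing $f$ by $(r\beta)*f$ gives a sharp chart.
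\end{proof}

We cannot simply iterate this lemma, since the number of iterations would be infinite. Instead we minimize a penalized error, as in Ekeland's variational principle \cite{Ek}.

\begin{proposition}\label{dichotomy}
Let $\eta$ be a positive infinitesimal. Either there is an $\eta$-chart on $\Omega_\rho$, or for some $r\ge\eta$ there is a sharp $r$-chart on $\Omega_\rho$ with $\ell\ne0$.
\end{proposition}

\begin{proof}
Let $X_\rho=\{x\in X:|f_0(x)|\le\rho\}$. For $c$ near $c_0$, and an internal function $f$ on $X_\rho$ near $f_0$, let $r(c,f)$ be the largest of $\eta$, $|J(c)|$ and the numbers
\[|f(z)-f(x)*f(y)|\qquad(x,y,z\in X_\rho,\ \ |\theta(z^{-1}xy)|\le4).\]
Since $X_\rho$ is hyperfinite, we can choose $(c,f)$ to minimize
\[r(c,f)^{1/2}+|c-c_0|+\max_{X_\rho}|f-f_0|.\]
The minimum is infinitesimal, because the value at $(c_0,f_0)$ is.

Put $r=r(c,f)$, and extend $f$ to $\Omega_\rho$ by using a nearest point of $X$. We have $f(1)=O(r)$, so taking $y=1$ shows that $f$ changes by $O(r)$ between points of $X_\rho$ at $\theta$-distance at most $4$. Two points of $X_\rho$ in the same coset of $\N$ inside $\Omega_\rho$ are joined by a finite chain of such steps. It follows that $(c,f)$ is an $r$-chart on $\Omega_\rho$. If $r=O(\eta)$ we are done, so suppose that $\eta=o(r)$.

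Let $(c',f')$ be given by Lemma \ref{sharpen}. Each point of $X_\rho$ is within $\theta$-distance $4$ of a product of two points of $X\cap\Omega_\rho$, so $f'-f=O(r)$ on the whole of $X_\rho$. If $\ell=0$, then $f'=o(r)$ on $\N$, and hence $r(c',f')=o(r)$. In passing to $(c',f')$, the first term of our expression would then fall by $(1-o(1))r^{1/2}$, while the others would rise by only $O(r)$. This contradicts minimality, so $\ell\ne0$.
\end{proof}

\section{Removing the noise}

We return to the frame of Lemma \ref{start}, and in this section $\theta$ is its function. We shall replace $A_0$ by subsets of products $G\times L$. In any such product, $\pr$ is the projection to $G$, and $\I$ stands for $\I_0\times\{1\}$.

\begin{definition}
Let $L$ be an internal Lie group of standard dimension, with a basis of its Lie algebra for which the structure constants are finite. Let $E\subset L$ be an internally compact set on which $\mathrm{Ad}$ is finite, and let $V$ be a subspace of $V_0$. An internal symmetric set $A\subset A_0^k\times E$ is a \emph{cover with noise $V$} if the following hold.
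\begin{enumerate}
\item[(C1)] $\pr(A)\I_0$ is thick in $\gen{A_0}$.
\item[(C2)] $A^2\subset FA\I$ for some finite set $F\subset\gen A$.
\item[(C3)] There is an internal neighbourhood $W$ of the identity in $L$, with $\{1\}\times W\subset A$, such that among pairs $(u,w)\in\N_0\times W$, those with $\st\theta(u)\in V$ belong to $A\I$, and those that belong to $A^2\I$ have $\st\theta(u)$ in finitely many cosets of $V$.
\end{enumerate}
\end{definition}

The set $A_0$ is itself a cover, with $L$ trivial and noise $V_0$. The important point about (C2) is that there is no error in the $L$-coordinate. To apply the previous section, we view that coordinate at an extremely fine scale. Take an infinite $\lambda$ so large that $\exp$ is injective on the vectors $y/\lambda$ with $y$ finite, and maps them into $W$. Let
\[\N_\lambda=\{(u,\exp(y/\lambda))\in\gen A:\ u\in\N_0,\ \st\theta(u)\in V,\ y\text{ finite}\},\]
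and map this group to $V\times\R^{\dim L}$ by $(\st\theta(u),\st y)$. Let $\I_\lambda$ be the kernel, and note that $\I_\lambda\subset A\I$.

\begin{lemma}\label{coverframe}
These data form a frame. Moreover, for every $k$ the elements $(u,\exp(y/\lambda))\in A^k$ with $u\in\N_0$ and $y$ finite have $\st\theta(u)$ in finitely many cosets of $V$.
\end{lemma}

\begin{proof}
Finitely many translates of $A\I$ cover $A^k$, and two elements in the same translate have their quotient in $A^2\I$. So the second statement follows from (C3). It implies that the homomorphism is definable. It also implies that conjugation by an element of $\gen A$ maps $V$ into finitely many cosets of $V$, and hence into $V$. Thus $\N_\lambda$ and $\I_\lambda$ are normal.

Surjectivity and (F1) follow from (C3), and (F2) from (C2). For (F3), divide $A_0^k\times E$ into hyperfinitely many cells, so small that the quotient of two points in one cell has its second coordinate in $\exp\{y/\lambda:|y|\le1\}$, and has a $\theta$-value too small to be near any of the non-trivial cosets just found.
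\end{proof}

For each $k$, overspill gives a hyperfinite set $X_k\subset A_0^k$ with $A_0^k\subset X_k\I_0$. Fix, once and for all, an infinite integer $n$ larger than every $|X_k|$, and let $\eta=n^{-2n}$.

Given a cover, choose $\lambda_0$ as above. Let $T$ be the set of $g\in A^2\I_{\lambda_0}$ such that both $\pr(g)$ and its inverse act on $V_0$ within $1/100$ of the identity. This set is closed and symmetric, it contains $\N_{\lambda_0}$, and it is thick by the pigeonhole principle. Let $\pi$ be the Lie model given by Proposition \ref{model}. A subgroup of $\mathrm{GL}(V_0)$ within $1/2$ of the identity is trivial, so
\begin{equation}\label{trivial}
\pr(\ker\pi)\text{ acts trivially on }V_0.
\end{equation}
Now put $\lambda=\lambda_0/\eta$. Then $\pi$ is also a Lie model for the frame with parameter $\lambda$, and it is to this frame that we apply Section \ref{improve}. We may assume that $\Omega_{3\rho}\subset A^k\I$.

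Both alternatives in Proposition \ref{dichotomy} will be handled by the same construction. Given a chart $(c,f)$ on $\Omega_\rho$, say that a positive infinitesimal $e$ \emph{bounds its errors} if (\ref{chart}) holds with $O(e)$, and for each $g\in\Omega_{\rho/2}$ there is $g_0\in A^k\cap g\I$ with $f(g_0)=f(g)+O(e)$. For an $r$-chart we can take $e=r$. For a sharp $r$-chart we can take $e=o(r)$, because each $\Omega_s$ is a countable union of internal sets.

Apply Proposition \ref{lift} to $c$ and $e$. Let $P$ be the internal simply connected Lie group with Lie algebra $\mathfrak p\otimes\sR$. Since the structure constants are finite, a standard multiple of the Euclidean norm on this algebra satisfies $\|[x,y]\|\le\|x\|\|y\|$. By a theorem of Lazard and Tits \cite{LT}, the exponential map of a simply connected Lie group is injective on the open ball of radius $\pi$ for such a norm. Comparing the two series term by term shows that $p(y*y')=py*py'+O(e)$ for $y,y'$ in a small standard ball.

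For an infinitesimal $\omega$ with $e=o(\omega)$, and a small $s>0$, define
\[S=\{(g,\exp y):\ g\in A^k,\ |f_0(g)|\le\rho/2,\ \|y\|<s,\ |f(g)-py|<\omega\},\qquad A'=S\cup S^{-1}.\]

\begin{lemma}\label{fibre}
If $s$ is small enough, then the following hold.
\begin{enumerate}
\item[(a)] Each element of $(A')^{4m}$ is $(g,\exp y)$ with $g\in\Omega_{\rho/4}$, $\|y\|<1$ and $f(g)-py=O(\omega)$.
\item[(b)] $(A')^2\subset FA'\I$ for some finite set $F\subset(A')^2$.
\item[(c)] $\pr(S)\I_0$ is thick in $\gen{A_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $f$ and $p$ are both multiplicative up to $O(e)$.

For (b), write $v=f(g)-py$. Given a standard $\epsilon>0$, divide $(A')^2$ into finitely many classes, within each of which $y$ varies by at most $\epsilon$ and $v$ by at most $\epsilon\omega$. The function $(a,b)\mapsto(-a)*b$ is smooth and vanishes on the diagonal. So for two elements of the same class,
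\[f(g^{-1}g')-p((-y)*y')=O\big(|v-v'|+|v|\,\|y-y'\|\big)+o(\omega),\]
with an implied constant independent of $\epsilon$. For small $\epsilon$ the left-hand side has size at most $\omega/2$, and $\|(-y)*y'\|<s$. Replacing $g^{-1}g'$ by a representative in $A^k$, we see that the quotient of the two elements lies in $S\I$.

For (c), note that $p$ has a right inverse with finite entries. Hence, for some $s'>0$, every element of $\Omega_{s'}$ is congruent mod $\I$ to the first coordinate of a point of $S$. Now use the thickness of $\Omega_{s'}$ and (C1).
\end{proof}

\begin{lemma}\label{step}
If there is a sharp $r$-chart on $\Omega_\rho$ with $r\ge\eta$ and $\ell\ne0$, then there is a cover whose noise is a proper subspace of $V$.
\end{lemma}

\begin{proof}
We first show that $\ell$ vanishes on $\{0\}\times\R^{\dim L}$. Let $y$ be standard, and let $u=(1,\exp(y/\lambda))$. For $j\le1/r$ the powers $u^j$ lie in $\N_{\lambda_0}\subset\ker\pi$, so $f(u^j)\approx0$. But $f(u^{j+1})-f(u^j)=r\ell(0,y)+o(r)$, uniformly in $j$. Summing over $j$ gives $\ell(0,y)=0$. Therefore $V'=\{v\in V:\ell(v,0)=0\}$ is a proper subspace of $V$.

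Let $W_1=\exp\{y:|y|\le\lambda^{-2}\}\subset L$, so that $\{1\}\times W_1\subset\I_\lambda$. By (C3), for each finite $v\in{}^*V'$ and each $w\in W_1$ there exists $(u,w)\in A$ with $\theta(u)\approx v$, and then $f(u,w)=o(r)$. By saturation we can choose $e=o(r)$ that bounds the errors of the chart, and is also so large that $|f(1,w)|\le e$ and that such a pair always exists with $|f(u,w)|\le e$. Form $A'\subset G\times(L\times P)$ with $\omega=\sqrt{er}$.

We claim that $A'$ is a cover with noise $V'$. Lemma \ref{fibre} gives (C1) and (C2). For (C3) take the neighbourhood $W_1\times W_2$, where $W_2=\exp\{y:\|y\|\le e\}\subset P$. Our choice of $e$ gives everything except the statement about cosets.

So consider the elements of $(A')^2$ that lie in $\N_0\times W_1\times W_2$. By Lemma \ref{coverframe}, their values of $\st\theta$ lie in finitely many cosets of $V$. If two of them give the same coset, then their quotient is $(g,\exp y)$ with $g\in\N_\lambda$ and $y=O(e)$. By Lemma \ref{fibre}(a), $f(g)=O(\omega)=o(r)$. Thus the two values lie in the same coset of $V'$.
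\end{proof}

\begin{proposition}\label{quotient}
There is an internal subset $H$ of some $A_0^k$ such that $H\I_0$ is a group that acts trivially on $V_0$. There are also internal $P$, $\Lambda$ and $\phi$ as in Theorem \ref{main}, with $C$ finite, that satisfy (ii)--(iv) with $A_0$ in place of $A$ and $\I_0$ in place of $B$.
\end{proposition}

\begin{proof}
Take a cover whose noise has the least possible dimension. By Proposition \ref{dichotomy} and Lemma \ref{step}, it has an $\eta$-chart $(c,f)$. For infinitesimal $\omega$ let
\[H_\omega=\{\pr(g):\ g\in A^k,\ |f_0(g)|\le\rho/2,\ |f(g)|\le\omega\}.\]
These sets increase with $\omega$, and they all lie in one $A_0^{k'}$. Fix an internal map from $A_0^{k'}$ to $X_{k'}$ that preserves cosets of $\I_0$. Among the infinitesimals $n\eta,n^2\eta,\dots,n^{n+2}\eta$ there are two consecutive ones, $\omega$ and $n\omega$, for which $H_\omega$ and $H_{n\omega}$ have the same image. Put $H=H_\omega$. Since $n$ is infinite,
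\[H\I_0=\pr\{g\in\Omega_{\rho/2}:f(g)=O(\omega)\}\,\I_0 .\]
By (\ref{chart}), the right-hand side is a group and is normalized by $\pr(\Omega_{\rho/4})$. By (\ref{trivial}), it acts trivially on $V_0$.

Form $A'$ with $e=\eta$, with this $\omega$, and with $s\le1/m$. Let $\Lambda$ be its projection to $P$. This set is open, symmetric and relatively compact, and it is an approximate subgroup by Lemma \ref{fibre}(b). For $x\in\Lambda^m$ choose, internally, an element $g$ with $(g,x)\in(A')^m$, and set $\phi(x)=\pr(g)$. Then (ii) holds.

If $(g,1)\in(A')^{3m}$, then Lemma \ref{fibre}(a) and the injectivity of $\exp$ give $f(g)=O(\omega)$, so $\pr(g)\in H\I_0$. This proves (iii). It also shows that $\pr(S)\subset\phi(\Lambda)H\I_0$, so (iv) follows from Lemma \ref{fibre}(c).
\end{proof}

\section{Obtaining the compact group}

It remains to describe $H$.

\begin{proposition}\label{compact}
There are an internal compact Lie group $Q$, with central identity component and with $\dim Q\le\dim V_0$, and an internal map $\psi:Q\to H$ that induces a homomorphism onto $\Gamma=H\I_0/\I_0$.
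\end{proposition}

\begin{proof}
We may replace $H$ by a hyperfinite subset with the same image in $\Gamma$. By saturation, $\Gamma\cap V_0$ is a closed subgroup of $V_0$. Let $W$ be its identity component, which is a subspace, and choose $\rho\le1$ such that every element of $\Gamma\cap V_0$ of length at most $2\rho$ belongs to $W$.

Let $Z$ be the set of $y\in H$ such that $|\theta(xyx^{-1}y^{-1})|\le1$ for every $x\in H$. For such a $y$, the map $x\mapsto\st\theta(xyx^{-1}y^{-1})$ is a homomorphism, because $\Gamma$ acts trivially on $V_0$. It is bounded, so it is zero. Thus the internal set $Z$ represents exactly the centre of $\Gamma$, and that centre contains $W$.

Choose internal operations on $Z$ that represent the group operations, write them additively, and measure discrepancies by $\theta$. By saturation there is an infinitesimal $\epsilon$ such that the laws of an abelian group hold up to $\epsilon$, discrepancies of size at most $\rho$ are additive up to $\epsilon$, and such discrepancies lie within $\epsilon$ of ${}^*W$. We may also assume that every vector of length at most $\rho$ in ${}^*W$ is within $\epsilon$ of some $\theta(z)$ with $z\in Z$. In particular, small discrepancies can be halved.

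\emph{Step 1: one-parameter subgroups.} Let $u_0\in Z$. We claim that there is an internal map $\gamma:{}^*\mathbb Z\to Z$ with $\gamma(1)=u_0$ that is additive up to $O(\epsilon)$.

Put $u_{i+1}=u_i+u_i$, and fix $J\in{}^*\mathbb N$. We shall define a function $h$ on the multiples of $2^{-J}$ in $[0,1)$, one denominator at a time, in such a way that $h(0)=0$, $h(2^{-i})=u_{J-i}$ and
\begin{equation}\label{halve}
2h(a)=h(\{2a\})+\lfloor2a\rfloor u_J+O(\epsilon).
\end{equation}
Let
\[\zeta(a,b)=h(a)+h(b)-h(\{a+b\})-\lfloor a+b\rfloor u_J,\]
and let $\Delta_i$ be the largest size of $\zeta(a,b)$ when $a$ and $b$ are multiples of $2^{-i}$. Suppose that $\Delta_{i-1}$ is less than a small standard constant.

For a new point $a=a'+2^{-i}$, the value $h(a')+u_{J-i}$ satisfies (\ref{halve}) up to $\Delta_{i-1}+O(\epsilon)$. We correct it by half the discrepancy. (No correction is needed when $a'=0$.) The new values of $\zeta$ are then $O(\Delta_{i-1}+\epsilon)$, and in particular they have size less than $\rho/2$. But (\ref{halve}) implies that $2\zeta(a,b)=\zeta(\{2a\},\{2b\})+O(\epsilon)$, so in fact $\Delta_i\le\Delta_{i-1}/2+O(\epsilon)$. By internal induction, $\Delta_J=O(\epsilon)$.

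Thus $t\mapsto h(2^{-J}t)$ is additive up to $O(\epsilon)$ on $\{0,\dots,2^J-1\}$, with a constant independent of $J$. Since $Z$ is hyperfinite, K\"onig's lemma gives such a map on ${}^*\mathbb N$. Setting $\gamma(-t)=-\gamma(t)$ proves the claim.

\emph{Step 2: the torus.} For each vector $v_j$ of a basis of $W$, apply Step 1 with $\theta(u_0)=\sqrt\epsilon\,v_j+O(\epsilon)$, and call the resulting map $\gamma_j$. Define $E:{}^*W\to Z$ by
\[E\Big(\sum_jt_jv_j\Big)=\sum_j\gamma_j(\lfloor t_j/\sqrt\epsilon\rfloor).\]
Then $E$ induces a homomorphism to $\Gamma$, and $\theta(E(t))\approx t$ for finite $t$. So two points of its kernel are either infinitesimally close or infinitely far apart.

Every point of the internal set $\{t:|\theta(E(t))|\le\rho/10\}$ is within $\rho/5$ of the kernel. Its classes under the relation $|t-t'|\le\rho$ therefore form an internal abelian group. Choose in each class $a$ a point $t_a$ that minimizes $|\theta(E(t_a))|$. Then $t_{a+b}\approx t_a+t_b$ uniformly, so the internal limit of $2^{-i}t_{2^ia}$ is a homomorphism that is infinitesimally close to $t_a$. Its image is a discrete subgroup $\Delta$ of ${}^*W$.

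If $E(t)=E(t')$, then $t-t'$ is infinitesimally close to $\Delta$. As $Z$ is hyperfinite, it follows that $\mathbb T={}^*W/\Delta$ is an internal torus. The map $E$ induces an embedding of $\mathbb T$, modulo its infinitesimals, onto a central subgroup $\Gamma_0$ of $\Gamma$ that contains $W$.

\emph{Step 3: the extension.} Two elements $x,y\in H$ are congruent mod $\Gamma_0$ if and only if $|\theta(E(t)^{-1}x^{-1}y)|\le\rho$ for some $t$. This is an internal condition, so $\Phi=\Gamma/\Gamma_0$ is a hyperfinite group. Choose an internal section $z:\Phi\to H$, and an internal function $b:\Phi^2\to\mathbb T$ such that $z(x)z(y)\equiv E(b(x,y))z(xy)$ mod $\I_0$.

Associativity in $\Gamma$ shows that the coboundary $\partial b$ is infinitesimal. It therefore lifts to an infinitesimal $3$-cocycle with values in ${}^*W$. Averaging over $\Phi$ in the last variable expresses this cocycle as $\partial\beta$, with $\beta$ infinitesimal. Then $b-\beta$ is an exact $\mathbb T$-valued cocycle. Let $Q$ be the central extension of $\Phi$ by $\mathbb T$ that it defines, and let $\psi(t,x)\in H$ be a representative of $E(t)z(x)$.
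\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\psi(Q)\I_0=H\I_0$. Propositions \ref{quotient} and \ref{compact} therefore give (i)--(iv) for $A_0$, with a finite constant and with errors in $\I_0$. By Lemma \ref{start}, these errors are infinitesimal, $A_0$ is contained in the square of the original set, and finitely many translates of $A_0$ cover that set. All the objects are internal, so by \L o\'s's theorem the conclusion holds for some of our supposed counterexamples, which is a contradiction.
\end{proof}

\section{Concluding remarks}

Theorem \ref{main} leaves three things open. First, as in \cite{BGT}, the proof gives no bound for $C$.

Secondly, we have described the subgroup $H$ and the quotient by $H$ separately, just as a coset nilprogression is described by a finite group and a quotient. We have not shown that $Q$ and $\Lambda$ can be combined inside a single Lie group. For that one would have to carry out Step 3 of Proposition \ref{compact} over $\Lambda$ instead of over a finite group, where simple averaging is not available.

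Thirdly, Corollary \ref{latin} assumes polynomial growth, and the construction in \cite{GL} does not supply it. We do not know whether every partial Latin square with many octahedra has a dense part with a metric model of polynomial growth. A positive answer would give, with Theorem \ref{main}, an unconditional description of partially associative operations in terms of Lie groups of bounded dimension.

\appendix
\section{Invariant measures and Lie models for frames}

The measure below is a normalized Haar measure. The construction of the Lie model follows Sanders \cite{San}, as adapted in \cite{BGT} and \cite{MW}. Versions of it for rough approximate subgroups appear in \cite{HRF} and \cite{RFW}.

\begin{proof}[Proof of Lemma \ref{measure}]
Let $X$ be a $(2k+3)$-net, with weights $w_x$. By (F1) and saturation, there is a hyperfinite measure $\kappa$ on $A\cap\N$ whose image under $\st\theta$ is Lebesgue measure on the ball of radius $3$ in $V$. (If $V=0$, we take a unit mass.) Define
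\[\int\xi\,d\mu=|X|^{-1}\sum_{x\in X}\int w_x(xu)\xi(xu)\,d\kappa(u).\]
The total mass is finite. The weights sum to $1$ on the supports of $\xi$ and $\xi(a\,\cdot)$, so
\begin{align*}
\int\xi(ag)\,d\mu(g)&=|X|^{-1}\sum_{x,y}\int w_x(xu)\,w_y(axu)\,\xi(axu)\,d\kappa(u),\\
\int\xi\,d\mu&=|X|^{-1}\sum_{x,y}\int w_x(a^{-1}yu)\,w_y(yu)\,\xi(yu)\,d\kappa(u).
\end{align*}
Only pairs with $|\theta(y^{-1}ax)|\le5$ contribute, and there are $O(|X|)$ of them. For each such pair the two integrands induce continuous functions on $V$ that are translates of each other, so the two integrals are infinitesimally close. This proves invariance.

By (F2), some translate of $A\I$ contains a positive proportion of $X$. Translating back, and passing to nearest points of $X$, we find that a positive proportion of $X$ lies in $A\N\subset A^2\I$. Each such point $x$ contributes at least a constant times $|X|^{-1}$ to the measure of $x\N\subset A^3\I$.
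\end{proof}

We write $\mu$ for the Loeb measure as well. Let $T_1\supset T_2\supset\cdots$ be internal subsets of some $A^k$. The indicator function of the closed set $(\bigcap_i T_i)\I$ is the decreasing limit of the standard parts of the regular functions
\[\xi_i(g)=\max\big(0,\,1-i\inf_{t\in T_i}|\theta(t^{-1}g)|\big).\]
So, provided that the exponent in Lemma \ref{measure} is large enough for the sets concerned, $\mu$ is left invariant on closed sets, and closed thick sets have positive measure. By saturation, products and intersections of closed sets are closed.

\begin{lemma}\label{sanders}
If $S$ is closed, thick and symmetric, then for every standard $j$ there is a closed thick symmetric set $S'$ with $(S')^j\subset S^4$.
\end{lemma}

\begin{proof}
Let $\epsilon=1/(5j)$, let $t_0=\mu(S)$, and let $t_{i+1}=t_i^2/(2\mu(S^2))$. Let $a_i$ be the infimum of $\mu(YS)$ over closed sets $Y\subset S$ with $\mu(Y)\ge t_i$. The $a_i$ decrease and are at least $\mu(S)$, so $a_{i+1}\ge(1-\epsilon)a_i$ for some $i$. Choose such a set $Y$ with $\mu(YS)\le(1+\epsilon)a_i$, and let
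\[S'=\{g\in S^2:\mu(gY\cap Y)\ge t_{i+1}\}.\]
This set is symmetric. It is closed, since $\mu(gY\cap Y)$ is the infimum of the standard parts of the internal functions $\int\xi_l(g^{-1}h)\xi_l(h)\,d\mu(h)$, where the $\xi_l$ are the functions above for $Y$. By the Cauchy--Schwarz inequality, among any sufficiently large finite number of elements of $S$ there are two whose quotient lies in $S'$. So $S'$ is thick.

If $g\in S'$, then $\mu(gYS\cap YS)\ge\mu((gY\cap Y)S)\ge(1-\epsilon)a_i$, and therefore $\mu(gYS\,\triangle\,YS)\le4\epsilon\mu(YS)$. By induction on the length, every product $g$ of at most $j$ elements of $S'$ satisfies $gYS\cap YS\ne\emptyset$, and so lies in $S^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Let $T_0=T$. Given $T_i$, use Lemma \ref{sanders} to find a closed thick symmetric set $S$ with $S^{18}\subset T_i^4$. Choose a finite set $F$ with $A\subset FS$, and let $T_{i+1}=\bigcap_{f\in F}fS^2f^{-1}$. This set is closed and symmetric, and it is thick by the pigeonhole principle. Since $A\subset SF^{-1}$, we have $aT_{i+1}^8a^{-1}\subset T_i^4$ for every $a\in A$.

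It follows that $T_\infty=\bigcap_iT_i^4$ is a normal subgroup of $\gen A$, and that the images of the sets $T_i^4$ form a base of neighbourhoods for a metrizable group topology on $\gen A/T_\infty$. The image of a closed set is totally bounded by thickness and complete by saturation. So the group is locally compact and second countable.

A compact set is a countable intersection of finite unions of translates of basic neighbourhoods, so its preimage is closed. Two disjoint closed sets can be separated inside $A^k$ by an internal set, so the quotient map is definable.

The closure of the image of $\N$ is a compact normal subgroup contained in the image of $T$, and we factor it out. The Gleason--Yamabe theorem (see \cite[Appendix B]{BGT}) states that a locally compact group has an open subgroup that is a connected Lie group modulo a compact normal subgroup, and that the latter can be taken inside any given neighbourhood of the identity. Apply it with the image of $T^4$ as the neighbourhood. The resulting homomorphism is a Lie model, and its kernel is contained in $T^4\,T\,T_\infty\subset T^9$.
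\end{proof}

\end{document}
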